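\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title{Liouville theorems for H\'enon and anisotropic $p$-Laplace equations up to the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Hardy--H\'enon equation
$$\Delta_pu+|x|^au^{q-1}=0$$
has no positive solution in $\R^n$ when $1<p<n$, $a>-p$ and $p<q<\frac{p(n+a)}{n-p}$. No symmetry, growth or energy condition is assumed, and the upper bound on $q$ is optimal. This settles the Hardy--H\'enon Liouville problem for the $p$-Laplacian. We also prove the Gidas--Spruck theorem for the anisotropic equation $\sum_i\partial_i(|\partial_iu|^{p_i-2}\partial_iu)+u^{q-1}=0$, for every $q$ strictly between $\max_ip_i$ and the anisotropic Sobolev exponent. The proofs use the energy--momentum tensor, which we show to be positive semidefinite on average, up to terms that can be absorbed.
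\end{abstract}

\section{Introduction}\label{sec:intro}

Let $\Delta_pu=\dv(|\nabla u|^{p-2}\nabla u)$ with $1<p<n$. By the theorems of Gidas and Spruck \cite{GS81} for $p=2$ and of Serrin and Zou \cite{SZ02} in general, the equation $\Delta_pu+u^{q-1}=0$ has no positive solution in $\R^n$ when $p<q<p^*:=\frac{np}{n-p}$. We consider two problems on the scope of this result.
\begin{itemize}
\item[(1)] Let $a>-p$. Does the Hardy--H\'enon equation
\begin{equation}\label{henon}
\Delta_pu+|x|^au^{q-1}=0\quad\text{in }\R^n
\end{equation}
have no positive solution in the whole range $p<q<p^*(a):=\frac{p(n+a)}{n-p}$?
\item[(2)] Let $p_1,\dots,p_n>1$ with $\sum_i\frac1{p_i}>1$. Does the anisotropic equation
\begin{equation}\label{aniso}
\sum_{i=1}^n\partial_i(|\partial_iu|^{p_i-2}\partial_iu)+u^{q-1}=0\quad\text{in }\R^n
\end{equation}
have no positive solution in the whole range $\max_ip_i<q<\bar p^*:=n\big(\sum_i\frac1{p_i}-1\big)^{-1}$?
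\end{itemize}
For $p=2$, the first problem is the conjecture studied by Phan and Souplet \cite{PS12}. It was solved by reflection methods, see \cite{GW17,DQ23}, and its version for semilinear systems was recently proved in \cite{OAI26}. For $p\neq2$ there is no Kelvin transform and no Green representation. Nonexistence is known for radial solutions \cite{CFM96}, and for supersolutions when $q-1\leqslant\frac{(n+a)(p-1)}{n-p}$ \cite{BP01,MP01}. The main difficulty is the range $p^*\leqslant q<p^*(a)$, where the universal pointwise estimates of \cite{SZ02} fail. For the second problem, Dirichlet problems were studied in \cite{FGK04} and differential inequalities in \cite{DA09}. To our knowledge, neither problem has been solved in the stated range.

We answer both questions affirmatively, for more general nonlinearities. Throughout, $f\in C([0,\infty))$, $F(t)=\int_0^tf$, and
\begin{equation}\label{f}
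0<q_0F(t)\leqslant tf(t)\leqslant qF(t)\quad\text{for }t>0,\qquad\text{where }p<q_0\leqslant q .
\end{equation}
The function $f$ need not be monotone or differentiable.

\begin{theorem}\label{thm:henon}
Let $1<p<n$ and $a>-p$, and let $K\in C^1(\R^n\setminus\{0\})$ be positive and homogeneous of degree $a$. Suppose that \eqref{f} holds with $q<p^*(a)$. If $u\geqslant0$ is a weak solution of
$$\Delta_pu+K(x)f(u)=0\quad\text{in }\R^n\setminus\{0\}$$
which is bounded near the origin, then $u\equiv0$.
\end{theorem}

For $q\geqslant p^*(a)$ it is classical that \eqref{henon} has a positive radial solution, since Pohozaev's identity prevents the radial solution with $u(0)=1$ from vanishing; see \cite{CFM96}. Hence we obtain a complete criterion.

\begin{corollary}
Let $1<p<n$, $a>-p$ and $q>p$. Equation \eqref{henon} has a positive locally bounded weak solution if and only if $q\geqslant p^*(a)$.
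\end{corollary}

For the second problem our result is the following.

\begin{theorem}\label{thm:aniso}
Let $p_1,\dots,p_n>1$, $\sum_i\frac1{p_i}>1$ and $p=\max_ip_i$. Suppose that \eqref{f} holds with $q<\bar p^*$. Then every nonnegative locally bounded weak solution of
$$\sum_{i=1}^n\partial_i(|\partial_iu|^{p_i-2}\partial_iu)+f(u)=0\quad\text{in }\R^n$$
vanishes identically.
\end{theorem}

The exponent is again sharp. For $q=\bar p^*>p$, the extremals of the anisotropic Sobolev inequality found by El Hamidi and Rakotoson \cite{ER07} give nontrivial solutions of \eqref{aniso}.

Our identity \eqref{id} resembles those in the vector field method of Obata \cite{Oba71} and Serrin--Zou \cite{SZ02}, in the invariant tensor form used by Ma, Wei, Wu and Zhu \cite{MWWZ26} on closed manifolds. They correct $\nabla(|\nabla u|^{p-2}\nabla u)$ by a multiple of $u^{-1}|\nabla u|^{p-2}\nabla u\otimes\nabla u$ and take the trace-free part $E$. The multiple is chosen to remove the nonlinearity from the divergence of $E$. They conclude from $E_{ij}E^{ji}\geqslant0$ and Young's inequality. The leading good term of their identity contains the factor $p^*-q$, so it is lost in the range that matters for \eqref{henon}.

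We write \eqref{id} in terms of a similar tensor, with two differences. First, we also leave the coefficient of the trace undetermined. When the dimension in it is replaced by $k=\frac{pq}{q-p}$, the divergence of $uE$ contains only the gradient of the weight. Contraction with the position vector then gives an identity of Pohozaev type with the factor $p^*(a)-q$. Second, we replace the pointwise sign of $E_{ij}E^{ji}$ by an averaged sign of $E$ itself, valid for every $q>p$. This is Proposition \ref{prop:sign}, the main new step.

The proof of that proposition uses Brock's continuous Steiner symmetrization \cite{Bro95,Bro00}. Xu and Yang \cite{XY26} recently applied a Steiner deformation to singular solutions of the unweighted $p$-Laplace equation with two-sided power bounds. The plan of deriving a universal energy bound from a localized virial identity and an inequality for intervals on lines is due to \cite{OAI26}, in the semilinear case. Here we symmetrize an auxiliary local minimizer instead of the solution. This needs no a priori bound and works in one direction at a time, as Theorem \ref{thm:aniso} requires.

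We fix some notation. Subscripts of functions denote derivatives, and repeated tensor indices are summed. Both equations have the form
\begin{equation}\label{eq}
-\dv X=Kf(u),\qquad X=DL(\nabla u),
\end{equation}
where
$$\text{(I)}\quad L(\xi)=\frac{|\xi|^p}p,\qquad\text{or}\qquad\text{(II)}\quad L(\xi)=\sum_i\frac{|\xi_i|^{p_i}}{p_i},\quad p=\max_ip_i .$$
In case (I) we put $p_i=p$. In both cases $L\leqslant\xi\cdot DL\leqslant pL$. A \emph{weak solution} in an open set is a nonnegative $u\in W^{1,1}_{\rm loc}\cap L^\infty_{\rm loc}$ with $L(\nabla u)\in L^1_{\rm loc}$ that satisfies \eqref{eq} in distributions. By mollification, any bounded compactly supported $\varphi$ with $L(\nabla\varphi)\in L^1$ is a test function. We write
$$\cD=L(\nabla u)+F(u).$$
Unless stated otherwise, $C$ and $N$ denote constants, changing from line to line, that depend only on $n$, the exponents and $K$. We use the following standard facts.
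\begin{enumerate}
\item \textbf{Regularity.} In case (I), $u\in C^1$ and $X\in W^{1,2}_{\rm loc}$ wherever $K$ is locally bounded \cite{DiB83,Tol84,ACF23}. On a connected set, either $u>0$ or $u\equiv0$.

\item \textbf{Growth of $F$.} By \eqref{f}, $F(t)/t^{q_0}$ is nondecreasing and $F(t)/t^q$ is nonincreasing. Also $f(s)\leqslant\frac q{q_0}f(t)$ for $s\leqslant t$.

\item \textbf{Young's inequality.} Suppose $F(1)=1$, so that $F(t)\geqslant t^{q_0}$ for $t\geqslant1$. Fix $\gamma=\frac{p+q_0}2$. For $M\geqslant1$, $0<\eta\leqslant1$, $t\geqslant0$ and $\xi\in\R^n$,
\begin{equation}\label{young}
\begin{split}
M(1+t)^\gamma&\leqslant\eta F(t)+C(M/\eta)^N,\\
Mt\,|DL(\xi)|&\leqslant\eta\big(L(\xi)+F(t)\big)+C(M/\eta)^N .
\end{split}
\end{equation}

\item \textbf{Caccioppoli's inequality.} For a cutoff $0\leqslant\vartheta\leqslant1$, the test function $\vartheta^pu$ gives
\begin{equation}\label{cacc}
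\int\vartheta^pL(\nabla u)\leqslant C\int_{\supp\vartheta}\big(KF(u)+L(u\nabla\vartheta)\big).
\end{equation}

\item \textbf{Iteration} \cite[Lemma 6.1]{Giu03}. If $\cE\geqslant0$ is bounded on $[1,2]$ and
\begin{equation}\label{iter}
\cE(s)\leqslant\tfrac12\cE(t)+A(t-s)^{-N}\quad\text{for }1\leqslant s<t\leqslant2,
\end{equation}
then $\cE(1)\leqslant C(N)A$.
\end{enumerate}

Section \ref{sec:henon} contains the differential identity and derives Theorem \ref{thm:henon} from it and Proposition \ref{prop:sign}. Section \ref{sec:aniso} derives Theorem \ref{thm:aniso} from the same proposition, which is proved in Section \ref{sec:sign}.

\section{The H\'enon equation: proof of Theorem \ref{thm:henon}}\label{sec:henon}

Let $u>0$ solve \eqref{eq} in case (I). For constants $c,k$ and a function $\alpha$ that will be chosen below, set
\begin{equation}\label{E}
E_{ij}=\partial_jX_i+c\frac{X_iu_j}u-\frac1k\Big(\Delta_pu+c\frac{|\nabla u|^p}u\Big)\delta_{ij}+K\frac{\alpha(u)}u\delta_{ij}.
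\end{equation}
The tensor of \cite{MWWZ26} corresponds to $k=n$ and $\alpha=0$.

Since $|\nabla u|^p=|X|^{p/(p-1)}$, the chain rule gives $u_i\partial_jX_i=\frac{p-1}p\partial_j|\nabla u|^p$. Moreover,
\begin{equation}\label{uX}
\dv(uX)=|\nabla u|^p-Kuf(u).
\end{equation}
Therefore, in distributions,
\begin{align*}
\partial_i(u\,\partial_jX_i)&=\frac{p-1}p\partial_j|\nabla u|^p-\partial_j(Kuf)+Kfu_j,\\
\partial_i(X_iu_j)&=\partial_j\dv(uX)-\partial_i(u\,\partial_jX_i)=\frac1p\partial_j|\nabla u|^p-Kfu_j .
\end{align*}
It follows that
$$\partial_i(uE_{ij})=\Big(\frac{p-1+c}p-\frac ck\Big)\partial_j|\nabla u|^p+\partial_j\Big[K\Big((1-c)F-\frac{k-1}kuf+\alpha\Big)\Big]-(1-c)FK_j .$$
We take
\begin{equation}\label{choice}
\frac1k=\frac1p-\frac1q,\qquad c=-\frac{p-1}pq,\qquad\alpha(t)=\frac{k-1}k\big(tf(t)-qF(t)\big).
\end{equation}
Then $1-c=\frac{k-1}kq>0$, and the first two terms on the right vanish. For $f(t)=t^{q-1}$ we have $\alpha=0$.

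\begin{lemma}\label{lem:id}
Let $E$ be given by \eqref{E} and \eqref{choice}, and suppose $x\cdot\nabla K=aK$. Put $\delta=\frac{n-p}p(p^*(a)-q)$. Then, in distributions,
\begin{equation}\label{id}
\begin{split}
\partial_i\Big(uE_{ij}x_j-c\Big(1-\frac nk\Big)uX_i\Big)&=(1-c)K\Big(\frac{n-p}puf(u)-(n+a)F(u)\Big)\\
&\leqslant-(1-c)\,\delta\,KF(u).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
We have $x_j\partial_i(uE_{ij})=-(1-c)aKF$ and
$$uE_{ii}=\Big(1-\frac nk\Big)\big(c|\nabla u|^p-Kuf\big)+n(1-c)K\Big(\frac{uf}q-F\Big).$$
Add these and subtract $c(1-\frac nk)$ times \eqref{uX}. Since $\frac nk+\frac nq-1=\frac{n-p}p$, we get the equality. The inequality follows from \eqref{f}.
\end{proof}

To use \eqref{id} with a cutoff we need a sign for $E$. In both cases (I) and (II), let
$$T_{ij}=\big(L(\nabla u)-KF(u)\big)\delta_{ij}-X_iu_j$$
be the energy--momentum tensor. In case (I), formulas \eqref{E}--\eqref{choice} give
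\begin{equation}\label{ET}
uE_{ij}=(1-c)T_{ij}+\partial_j(uX_i)-\dv(uX)\delta_{ij}.
\end{equation}
In particular, \eqref{id} is a form of Pohozaev's identity. The next statement places no upper restriction on $q$.

\begin{proposition}\label{prop:sign}
Let $O\subset B_3$ be open, and let $K$, $1/K$ and $\nabla K$ be bounded in $O$, with $K>0$. Suppose that \eqref{f} holds and $F(1)=1$, and let $u$ be a weak solution of \eqref{eq} in $O$. Let $\Xi\in C^1_c(O)$ be a field of symmetric positive semidefinite matrices, assumed diagonal in case {\rm(II)}. If $0<\tau<1$ and the $\tau$-neighbourhood $O_\tau$ of $\supp\Xi$ is relatively compact in $O$, then
\begin{equation}\label{sign}
\int T_{ij}\Xi_{ij}\geqslant-C\|\Xi\|_{C^1}\Big(\tau\int_{O_\tau}\cD+\tau^{-N}\Big).
\end{equation}
In case {\rm(I)}, if $u>0$, the same inequality holds with $uE_{ij}$ in place of $T_{ij}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:henon}]
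Suppose $u\not\equiv0$. Then $u>0$ in $\R^n\setminus\{0\}$. Note that $\delta>0$.

\medskip
\noindent\textbf{Step 1: a universal energy bound.}
Assume first that $F(1)=1$. The quantity $\cE(s)=\int_{B_s}KF(u)$ is finite, because $u$ is bounded near $0$ and $a>-n$. We claim that
\begin{equation}\label{universal}
\cE(1)\leqslant C .
\end{equation}

Let $1\leqslant s<t\leqslant2$ and $d=t-s$. Choose a smooth radial nonincreasing function $\phi$ with $\phi=1$ on $B_s$, $\phi=0$ outside $B_{s+d/3}$, and $\|\phi\|_{C^2}\leqslant Cd^{-2}$.

We may test \eqref{id} with $\phi$, although $\phi$ does not vanish near $0$. Indeed, \eqref{cacc} gives $\int_{B_{2\rho}\setminus B_\rho}|\nabla u|^p=O(\rho^{n-p})$ as $\rho\to0$, with a constant depending on $u$. By \eqref{ET}, the error caused by cutting off $B_\rho$ is at most
$$C\int_{B_{2\rho}\setminus B_\rho}\big(|\nabla u|^p+KF(u)+\rho^{-1}u|\nabla u|^{p-1}\big),$$
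which tends to zero. Thus
$$(1-c)\,\delta\,\cE(s)\leqslant-\int uE_{ij}\Xi_{ij}+C\int u|X||\nabla\phi|,\qquad\Xi_{ij}:=-\phi_ix_j=|\nabla\phi|\frac{x_ix_j}{|x|}.$$

The matrix $\Xi$ is positive semidefinite, and $\|\Xi\|_{C^1}\leqslant Cd^{-2}$. Apply Proposition \ref{prop:sign} in $O=\{\frac14<|x|<3\}$ with $\tau\leqslant d/3$, and apply \eqref{young} to the last integral. This gives
$$\cE(s)\leqslant Cd^{-2}\Big(\tau\int_{\{2/3<|x|<s+2d/3\}}\cD+\tau^{-N}\Big).$$
By \eqref{cacc} and \eqref{young}, the integral on the right is at most $C\cE(t)+Cd^{-N}$. Taking $\tau$ to be a small fixed multiple of $d^2$, we obtain \eqref{iter} with $A=C$. This proves \eqref{universal}.

\medskip
\noindent\textbf{Step 2: scaling.}
Now let $F(1)$ be arbitrary. For $0<\sigma<1$, define
$$R^{p+a}=\frac{\sigma^p}{F(\sigma)},\qquad\tilde u(x)=\frac{u(Rx)}\sigma,\qquad\tilde F(t)=\frac{F(\sigma t)}{F(\sigma)} .$$
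Then $\Delta_p\tilde u+K\tilde F'(\tilde u)=0$. The function $\tilde F$ satisfies \eqref{f} with the same exponents, and $\tilde F(1)=1$. So \eqref{universal} applies to $\tilde u$ and yields
$$\int_{B_R}KF(u)\leqslant CR^{n+a}F(\sigma)=C\sigma^pR^{n-p}.$$
We have $F(1)\sigma^q\leqslant F(\sigma)\leqslant F(1)\sigma^{q_0}$. Hence, as $\sigma\to0$, we have $R\to\infty$ and $\sigma^pR^{n-p}=O(\sigma^{p\delta/(p+a)})\to0$. Therefore $\int_{\R^n}KF(u)=0$, a contradiction.
\end{proof}

\section{The anisotropic equation: proof of Theorem \ref{thm:aniso}}\label{sec:aniso}

In case (II), Proposition \ref{prop:sign} controls only the diagonal of $T$. This suffices, because a suitable weighted trace of $T$ is negative up to a divergence.

\begin{proof}[Proof of Theorem \ref{thm:aniso}]
Here $K=1$. Put $b_i=\frac1{p_i}-\frac1{\bar p^*}$. Then $b_i>0$ and $\sum_ib_i=1$. Using $\dv(uX)=X\cdot\nabla u-uf(u)$, we find
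\begin{equation}\label{trace}
\sum_ib_iT_{ii}=\frac{X\cdot\nabla u}{\bar p^*}-F(u)\leqslant\frac{\dv(uX)}{\bar p^*}-\Big(1-\frac q{\bar p^*}\Big)F(u).
\end{equation}

Suppose first that $F(1)=1$. Let $\cE$, $s$, $t$, $d$ and $\phi$ be as in Section \ref{sec:henon}. Test \eqref{trace} with $\phi$, and apply Proposition \ref{prop:sign} in $O=B_3$ with $\Xi=\phi\operatorname{diag}(b_1,\dots,b_n)$. For $\tau\leqslant d/3$, inequalities \eqref{young} and \eqref{cacc} give
$$\cE(s)\leqslant Cd^{-2}\Big(\tau\int_{B_{s+2d/3}}\cD+\tau^{-N}\Big)\leqslant Cd^{-2}\tau\,\cE(t)+C(d\tau)^{-N}.$$
As before, we conclude that $\int_{B_1}F(u)\leqslant C$.

In general, let $0<\sigma<1$ and $R_i=\sigma F(\sigma)^{-1/p_i}$. The function $\sigma^{-1}u(R_1x_1,\dots,R_nx_n)$ solves the equation with $F$ replaced by $F(\sigma t)/F(\sigma)$. Hence
$$\int_{\{\sum_ix_i^2/R_i^2<1\}}F(u)\leqslant CF(\sigma)\prod_iR_i=C\Big(\frac{\sigma^{\bar p^*}}{F(\sigma)}\Big)^{n/\bar p^*}.$$
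Let $\sigma\to0$. Each $R_i$ tends to infinity since $q_0>p$, and the right side tends to zero since $q<\bar p^*$. Thus $u\equiv0$.
\end{proof}

\section{The sign of the tensor: proof of Proposition \ref{prop:sign}}\label{sec:sign}

We first recall continuous Steiner symmetrization \cite{Bro95}, \cite[Sections 2 and 3]{Bro00}. To each $t\geqslant0$ and each measurable $S\subset\R$ of finite measure it assigns a set $S^t$ with the following properties, up to null sets:
\begin{itemize}
\item $|S^t|=|S|$, and $S\subset\tilde S$ implies $S^t\subset\tilde S^t$;
\item an interval with centre $m$ is sent to the interval of the same length with centre $e^{-t}m$.
\end{itemize}
Write $x=(x_1,y)$. Applying this operation to the sets $\{w(\cdot,y)>s\}$ defines a rearrangement $w^t$ of a function $w\geqslant0$. The map $w\mapsto w^t$ is nonexpansive in $L^1$, and
$$\|\nabla w^t\|_r\leqslant\|\nabla w\|_r\qquad\text{for }0\leqslant w\in W^{1,r}(\R^n),\quad1<r<\infty .$$
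The operation commutes with rescalings of the individual coordinates. Hence also $\|\partial_iw^t\|_r\leqslant\|\partial_iw\|_r$ for each $i$. By mollification and lower semicontinuity, in both cases (I) and (II),
\begin{equation}\label{brock}
\int L(\nabla w^t)\leqslant\int L(\nabla w)
\end{equation}
for all compactly supported $0\leqslant w\in W^{1,1}(\R^n)$.

The proposition will follow by averaging an estimate on small balls. For $0<\varepsilon<1$, consider the concentric sets
$$B=B_\varepsilon(z),\qquad B'=B_{2\varepsilon}(z),\qquad B^*=B_{4\sqrt n\,\varepsilon}(z),\qquad\Sigma=B_{\varepsilon+\varepsilon^2}(z)\setminus B,$$
and, for a sufficiently large fixed $N$, the error
$$\cR=\cR_z=\int_\Sigma\cD+\varepsilon\int_{B^*}\cD+\varepsilon^{-N}.$$

\begin{lemma}\label{lem:local}
Let $K$, $f$ and $u$ be as in Proposition \ref{prop:sign}, and suppose $B^*\Subset O$. Let $\omega$ be any unit vector in case {\rm(I)}, and a coordinate vector in case {\rm(II)}. Then, for $0<\tau<1$,
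$$\int_BT_{ij}\omega_i\omega_j\geqslant-C\tau\int_B\cD-C\tau^{-1}\cR .$$
\end{lemma}

\begin{proof}
We may assume that $z=0$ and that $\omega$ is the first coordinate vector. Put $K_0=\inf_{B'}K$. Then $0\leqslant K-K_0\leqslant C\varepsilon$ in $B'$.

\medskip
\noindent\textbf{Step 1: a compactly supported minimizer below $u$.}
For $s\geqslant0$, let $\hat s=\min\{s,u(x)\}$ and
$$g(x,s)=\begin{cases}K_0\max_{[\hat s,\,u(x)]}f,&x\in B,\\ K_0f(\hat s),&x\in B'\setminus B,\\ 0,&x\notin B',\end{cases}\qquad G(x,s)=\int_0^sg(x,\sigma)\,d\sigma .$$
The function $g$ is bounded, nonnegative and continuous in $s$. With $\gamma$ as in \eqref{young}, let
$$H(s)=C_0\varepsilon^{-p}(s+s^\gamma).$$
Since $1<p_i\leqslant p<\gamma$, we can fix $C_0\geqslant1$, depending only on the exponents, so that
$$r_i:=\int_0^\infty\Big(\frac{p_i}{p_i-1}H(s)\Big)^{-1/p_i}ds\leqslant\varepsilon\qquad\text{for all }i .$$
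By \eqref{young},
\begin{equation}\label{H}
\int_{B^*}\big(H(u)+uH'(u)\big)\leqslant C\cR .
\end{equation}

Let $\cK$ be the class of bounded nonnegative $w\in W^{1,1}(\R^n)$ that vanish outside $B^*$ and satisfy $L(\nabla w)\in L^1$. On $\cK$ consider
$$J(w)=\int\big(L(\nabla w)+H(w)-G(x,w)\big).$$
Truncation at a fixed level where $H'\geqslant\sup g$ does not increase $J$. So the direct method gives a minimizer $w\in\cK$. It satisfies
\begin{equation}\label{VI}
\int DL(\nabla w)\cdot\nabla(\varphi-w)+\big(H'(w)-g(x,w)\big)(\varphi-w)\geqslant0\qquad\text{for all }\varphi\in\cK .
\end{equation}
We claim that
\begin{equation}\label{w}
\supp w\subset[-3\varepsilon,3\varepsilon]^n\Subset B^*,\qquad w\leqslant u\ \text{ in }B^* .
\end{equation}

Fix $i$. Define $\psi$ on $(0,r_i]$ by $\int_{\psi(r)}^\infty(\frac{p_i}{p_i-1}H)^{-1/p_i}=r$, and let $\psi=0$ on $[r_i,\infty)$. Then $\psi\in C^1(0,\infty)$, $\psi(0+)=\infty$, and $(|\psi'|^{p_i-2}\psi')'\leqslant H'(\psi)$ weakly. Hence $W=\psi(\pm x_i-2\varepsilon)$ satisfies
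$$-\dv DL(\nabla W)+H'(W)\geqslant0\quad\text{in }\{\pm x_i>2\varepsilon\},$$
and $g=0$ in this half-space. The function $(w-W)_+$ vanishes near its boundary, and we extend it by zero. Taking $\varphi=w-(w-W)_+$ in \eqref{VI}, we obtain
$$\int_{\{w>W\}}\big(DL(\nabla w)-DL(\nabla W)\big)\cdot\nabla(w-W)+\big(H'(w)-H'(W)\big)(w-W)\leqslant0 .$$
Thus $w\leqslant W$, which proves the first claim.

On $\{w>u\}$ we have $g(x,w)\leqslant Kf(u)$. So the choice $\varphi=w-(w-u)_+$, together with \eqref{eq}, gives $\int(DL(\nabla w)-X)\cdot\nabla(w-u)_+\leqslant0$. The second claim follows from the strict convexity of $L$.

\medskip
\noindent\textbf{Step 2: $w$ is close to $u$ in $B$ and small outside $B$.}
Let $\zeta=\mathbf 1_B\nabla u$, and set
$$\beta(\xi,\zeta)=L(\xi)-L(\zeta)-DL(\zeta)\cdot(\xi-\zeta)\geqslant0,\qquad\cB=\int\beta(\nabla w,\zeta).$$
Then
\begin{equation}\label{B}
\int_{\R^n\setminus B}L(\nabla w)\leqslant\cB=\int L(\nabla w)-\int_BL(\nabla u)+\int_BX\cdot\nabla(u-w).
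\end{equation}
Choose a cutoff $0\leqslant\chi\leqslant1$ with $\chi=1$ on $B$, $\chi=0$ outside $B\cup\Sigma$, and $|\nabla\chi|\leqslant C\varepsilon^{-2}$. Below, $\eta\in(0,1)$ is a small constant, and all terms containing $\nabla\chi$ are estimated by \eqref{young} and $w\leqslant u$.

We first compare $J(w)$ with $J(\chi u)$. We have $\int L(\nabla(\chi u))\leqslant\int_BL(\nabla u)+C\cR$. In $B$ we have $G(x,u)-G(x,w)\geqslant K_0f(u)(u-w)$, and in $B'\setminus B$ we have $G(x,w)=K_0F(w)$. So $J(w)\leqslant J(\chi u)$ and \eqref{H} give
\begin{equation}\label{a}
\int L(\nabla w)-\int_BL(\nabla u)\leqslant K_0\int_{B'\setminus B}F(w)-K_0\int_Bf(u)(u-w)+C\cR .
\end{equation}
Next, test \eqref{eq} with $\chi(u-w)$. On $\Sigma$, use $|X\cdot\nabla w|\leqslant\eta L(\nabla w)+C_\eta L(\nabla u)$. On $B$, use $(K-K_0)f(u)(u-w)\leqslant C\varepsilon F(u)$. The result is
\begin{equation}\label{b}
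\Big|\int_BX\cdot\nabla(u-w)-K_0\int_Bf(u)(u-w)\Big|\leqslant\eta\cB+C_\eta\cR .
\end{equation}
From \eqref{B}, \eqref{a} and \eqref{b},
\begin{equation}\label{c}
(1-\eta)\cB\leqslant K_0\int_{B'\setminus B}F(w)+C_\eta\cR .
\end{equation}

For the opposite direction, take $\varphi=w+(1-\chi)w$ in \eqref{VI}. By \eqref{f} and $\xi\cdot DL\leqslant pL$,
$$q_0K_0\int_{B'\setminus B}(1-\chi)F(w)\leqslant p\int_{\R^n\setminus B}L(\nabla w)+\int_\Sigma w|DL(\nabla w)||\nabla\chi|+\int wH'(w).$$
Since $\int_\Sigma F(w)\leqslant\cR$, this implies
\begin{equation}\label{d}
q_0K_0\int_{B'\setminus B}F(w)\leqslant(p+\eta)\cB+C_\eta\cR .
\end{equation}
As $q_0>p$, we can fix $\eta$ with $p+\eta<q_0(1-\eta)$. Then \eqref{c} and \eqref{d} yield
\begin{equation}\label{small}
\cB+\int_{B'\setminus B}F(w)\leqslant C\cR .
\end{equation}

Let $\Gamma(\xi)=L(\xi)-\xi_1\partial_1L(\xi)$, so that $T_{11}=\Gamma(\nabla u)-KF(u)$. In case (I) we have the elementary inequalities
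$$(|\xi|+|\zeta|)^{p-2}|\xi-\zeta|^2\leqslant C\beta(\xi,\zeta),\qquad(|\xi|+|\zeta|)^p\leqslant C\big(L(\zeta)+\beta(\xi,\zeta)\big).$$
The left side of the next formula is at most $C(|\xi|+|\zeta|)^{p-1}|\xi-\zeta|$. Hence Young's inequality gives
$$|\Gamma(\xi)-\Gamma(\zeta)|+|DL(\zeta)\cdot(\xi-\zeta)|\leqslant C\tau L(\zeta)+C\tau^{-1}\beta(\xi,\zeta).$$
In case (II) the same bound follows coordinate by coordinate. We also have $F(u)-F(w)\leqslant\frac q{q_0}f(u)(u-w)$ in $B$. Combining these facts with \eqref{b} and \eqref{small}, we obtain
\begin{equation}\label{close}
\int_BT_{11}\geqslant\int\Gamma(\nabla w)-K_0\int_BF(w)-C\tau\int_B\cD-C\tau^{-1}\cR .
\end{equation}

\medskip
\noindent\textbf{Step 3: dilating the intervals of the superlevel sets.}
For $t>0$, let $w_{[t]}$ be the symmetrization, at time $t$, of the stretched function $w(e^{-t}x_1,y)$. By \eqref{w}, $w_{[t]}\in\cK$ for small $t$. By \eqref{brock} and equimeasurability,
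$$\int L(\nabla w_{[t]})+H(w_{[t]})\leqslant e^t\int L(e^{-t}\partial_1w,\nabla_yw)+H(w).$$
Since $J(w_{[t]})\geqslant J(w)$, it follows that
\begin{equation}\label{var}
\int\Gamma(\nabla w)+H(w)\geqslant\liminf_{t\to0+}\frac1t\int\big(G(x,w_{[t]})-G(x,w)\big).
\end{equation}

For almost every $y$, the functions $u(\cdot,y)$ and $w(\cdot,y)$ are absolutely continuous in $B^*$. For such $y$ and almost every $s>0$, the set $\{w(\cdot,y)=s\}$ is finite and contains no local extremum. Then $\{w(\cdot,y)>s\}$ is a finite union of intervals $I$ with disjoint closures.

Stretching multiplies both the centre and the length of $I$ by $e^t$, and symmetrization returns the centre to its place. By monotonicity, $\{w_{[t]}(\cdot,y)>s\}$ therefore contains the interval concentric with $I$ of length $e^t|I|$. In particular $w_{[t]}\geqslant w$, and
$$\int\big(G(x,w_{[t]})-G(x,w)\big)=\int dy\int_0^\infty ds\int_{\{w_{[t]}(\cdot,y)>s\geqslant w(\cdot,y)\}}g(x_1,y,s)\,dx_1 .$$

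Call $I$ \emph{interior} if $\bar I\times\{y\}\subset B'$. At the endpoints of such an interval, $u\geqslant w=s$. Since $g\geqslant K_0f(\min\{s,u\})$ in $B'$, the lower limit of $g(\cdot,y,s)$ at each endpoint is at least $K_0f(s)$. For small $t$ the enlarged intervals are disjoint. As $g\geqslant0$, Fatou's lemma shows that the right side of \eqref{var} is at least
\begin{equation}\label{interior}
K_0\int dy\int_0^\infty f(s)\sum_{I\ \mathrm{interior}}|I|\;ds .
\end{equation}

Identify $I$ with $I\times\{y\}$. If $I$ meets $B$ and is not interior, it crosses $B'\setminus B$. In that case
$$|I\cap B|\leqslant2\varepsilon\leqslant2|I\cap(B'\setminus B)| .$$
By the layer cake formula, \eqref{interior} is thus at least $K_0\int_BF(w)-2K_0\int_{B'\setminus B}F(w)$. Using \eqref{H} and \eqref{small} in \eqref{var}, we arrive at
$$\int\Gamma(\nabla w)-K_0\int_BF(w)\geqslant-C\cR .$$
Together with \eqref{close}, this proves the lemma.
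\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sign}]
Take $\varepsilon=\tau^2/(4\sqrt n)$. Then $B^*\Subset O_\tau$ for every centre $z\in\supp\Xi$. Diagonalizing $\Xi(z)$ and applying Lemma \ref{lem:local} to its eigenvectors, we get
$$\Xi_{ij}(z)\int_{B_\varepsilon(z)}T_{ij}\geqslant-C\|\Xi\|_{C^0}\Big(\tau\int_{B_\varepsilon(z)}\cD+\tau^{-1}\cR_z\Big).$$
Integrate over $z\in\supp\Xi$ and divide by $|B_\varepsilon|$. Since $|T|\leqslant C\cD$, the resulting left side differs from $\int T_{ij}\Xi_{ij}$ by at most $C\varepsilon\|\Xi\|_{C^1}\int_{O_\tau}\cD$. Since $|\Sigma|\leqslant C\varepsilon|B_\varepsilon|$, Fubini's theorem gives
$$\frac1{|B_\varepsilon|}\int_{\supp\Xi}\cR_z\,dz\leqslant C\varepsilon\int_{O_\tau}\cD+C\varepsilon^{-N-n}.$$
As $\varepsilon\leqslant\tau^2$, we obtain \eqref{sign} after enlarging $N$.

Finally, in case (I), formula \eqref{ET} and an integration by parts give
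$$\int uE_{ij}\Xi_{ij}=(1-c)\int T_{ij}\Xi_{ij}-\int uX_i\big(\partial_j\Xi_{ij}-\partial_i\Xi_{jj}\big).$$
By \eqref{young}, the last integral is bounded in absolute value by $C\|\Xi\|_{C^1}\big(\tau\int_{O_\tau}\cD+\tau^{-N}\big)$. This proves the statement for $uE$.
\end{proof}

\end{document}
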